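\documentclass{article}
\usepackage{amsmath, amssymb, amsthm}

\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator*{\colim}{colim}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{hp}[thm]{Hypothesis}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\C{\mathbb C}
\def\Z{\mathbb Z}
\def\k{\mathbf k}
\def\cA{\mathcal A}
\def\cC{\mathcal C}
\def\cF{\mathcal F}
\def\cG{\mathcal G}
\def\cH{\mathcal H}
\def\cN{\mathcal N}
\def\cP{\mathcal P}
\def\cT{\mathcal T}
\def\ph{\phi}
\def\ps{\psi}
\def\Ph{\Phi}
\def\ep{\epsilon}
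\def\de{\delta}
\def\io{\iota}
\def\ze{\zeta}
\def\si{\sigma}
\def\Om{\Omega}
\def\ge{\geqslant}
\def\le{\leqslant}
\def\ls{\lesssim}
\def\ot{\otimes}

\title{Thomas--Yau--Joyce Existence Theorems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove a version of the existence part of the Thomas--Yau conjecture, in Joyce's formulation, for convex exact Calabi--Yau domains with trivial tangent bundle, in every dimension $n\ge2$.
The holomorphic volume form defines a Bridgeland stability condition on a sheaf-theoretic Fukaya category, and its semistable objects are represented by special Lagrangian integral cycles.
In particular, every closed exact graded Lagrangian is homologous to a sum of special Lagrangian cycles whose phases lie in the range of its own.
The proof is Perron's method for sheaves, with regularity supplied by a stability theorem in $\C^n.$
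\end{abstract}

\section{Introduction}
Thomas and Yau \cite{Th,TY} predicted that a graded Lagrangian can be replaced by a special Lagrangian exactly when it is stable.
They proved that the special Lagrangian is unique if it exists, and Imagi \cite{Im} extended this to immersed Lagrangians defining isomorphic objects of the Fukaya category.
The present paper is about existence.
In Joyce's formulation \cite[Conjecture 3.2]{J} the holomorphic volume form should define a Bridgeland stability condition \cite{Br} on a Fukaya category, enlarged to contain singular Lagrangians, whose semistable objects are the special Lagrangians.
We prove a statement of this form under:

\begin{hp}\label{hyp}
$(X,\lambda)$ is a compact connected Weinstein domain of real dimension $2n\ge4,$ with a complex structure compatible with $\omega=d\lambda$ and a holomorphic volume form $\Om.$
The complex vector bundle $TX$ is trivial.
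The boundary is convex in the sense that $X=\{\rho\le0\}$ for a defining function $\rho$ whose Hessian has positive trace on every Lagrangian plane near $\partial X.$
Here the metric is the conformal multiple of the K\"ahler metric for which $\Re\Om$ has comass $1$ at every point.
\end{hp}
No Ricci-flatness, symmetry or smallness is assumed.
The bundle $TX$ is automatically trivial if $n\le3$ or if $X$ is a Stein domain in a smooth affine complete intersection.
Large domains in the ALE Milnor fibres and in Stenzel's quadrics are examples.

By a {\it special Lagrangian cycle} of phase $\ph\in\R$ we mean an integral current without boundary, compactly supported in the interior $X^\circ$ and calibrated by $\Re(e^{-i\ph}\Om)$ in the sense of \cite{HL}.
The first result can be stated without categories.

\begin{thm}\label{A}
Let Hypothesis \ref{hyp} hold. Let $L\subset X^\circ$ be a closed connected embedded exact Lagrangian, graded by a lift $\theta:L\to\R$ of $\arg\Om|_L.$
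Then there are special Lagrangian cycles $S_1,\dots,S_m$ of phases $\ph_1,\dots,\ph_m$ with
\[\max\theta\ge\ph_1>\dots>\ph_m\ge\min\theta\quad\text{and}\quad[L]=[S_1]+\dots+[S_m]\in H_n(X,\Z).\]
In particular, $L$ is homologous to one special Lagrangian cycle unless $[L]$ is the sum of two classes whose periods are nonzero and have different arguments in $[\min\theta,\max\theta].$
\end{thm}

The $S_j$ are the Harder--Narasimhan factors of $L.$
In \S\ref{sec5} we define, by microlocal sheaf theory over any field $\k,$ a class of {\it branes} and a triangulated category $\cF(X)$ whose objects they are.
A brane $F$ has a compact support in $X^\circ$ and a closed $n$-current $[F],$ and it makes sense to say that $F$ has phase in $[a,b].$
Hamiltonian isotopic branes are isomorphic in $\cF(X).$
Every $L$ as above, spin unless $2=0$ in $\k,$ underlies a brane $F_L$ with current $[L]$ and phase $\theta.$
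Our main result is:

\begin{thm}\label{B}
Let Hypothesis \ref{hyp} hold. Let $\cP(\ph)\subset\cF(X)$ consist of the objects isomorphic to a brane of constant phase $\ph.$
\begin{itemize}
\item[\bf(i)] If $F$ is a brane of constant phase $\ph$ then $[F]$ is a special Lagrangian cycle of phase $\ph,$ with the same support as $F.$
\item[\bf(ii)] The currents define a homomorphism $K_0(\cF(X))\to H_n(X,\Z).$
With $Z(F):=\int_{[F]}\Om$ the pair $(Z,\cP)$ is a Bridgeland stability condition on $\cF(X)$ with the support property. Here phases are measured in radians.
\item[\bf(iii)] An object has all its Harder--Narasimhan phases in $[a,b]$ if and only if it is isomorphic to a brane with phase in $[a,b].$
\end{itemize}
\end{thm}

Call a brane {\it almost calibrated} if it has phase in a compact subinterval of $(-\frac\pi2,\frac\pi2).$
Yang Li's version \cite{YLi} of the Thomas--Yau conjecture then holds in $\cF(X),$ in both directions:

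\begin{cor}\label{Ccor}
For an almost calibrated brane $F\ne0$ exactly one of the following holds.
\begin{itemize}
\item[\bf(i)] $F$ is isomorphic in $\cF(X)$ to a brane of constant phase, carried by a special Lagrangian cycle homologous to $[F].$
\item[\bf(ii)] There is an exact triangle $F_1\to F\to F_2$ in $\cF(X)$ with $F_1,F_2$ nonzero and almost calibrated and $\arg Z(F_1)>\arg Z(F_2).$
\end{itemize}
\end{cor}

\begin{rem}
{\bf(i)}
The enlarged Fukaya category is not specified in \cite{J,YLi}, so a model has to be chosen.
Ours combines Tamarkin's category \cite{Tam} with the doubling construction \cite{Gui,NS} through which sheaves are compared with Floer theory in \cite{GPS}; see \cite{IK,LNS} for related categories.
It depends on $\Om$ only through its homotopy class.
We neither prove nor use a comparison with the holomorphic-curve definition, or independence of the auxiliary embedding in \S\ref{sec5}.
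We do not treat closed Calabi--Yau manifolds, and we claim nothing about mean curvature flow or about smoothness of the cycles.

{\bf(ii)}
In complex dimension one the stability conditions are constructed by Haiden, Katzarkov and Kontsevich \cite{HKK}.
In higher dimensions the results we know of use extra structure, such as a circle action \cite{LO}, a product decomposition \cite{Fan} or the geometry of K3 surfaces \cite{St}.
Li \cite{YLi} sets up a variational programme on Stein manifolds, and proves that special Lagrangians are semistable assuming transversality and positivity of certain moduli spaces.
Kapota and Solomon \cite{KaS} derive a statement like Theorem \ref{B} from conjectures on special Lagrangian webs, which they verify for the two-torus.
Haiden, Katzarkov, Kontsevich and Pandit \cite{HKKP} formulate a sheaf-theoretic version of the conjecture for tori.

{\bf(iii)}
The index argument in the uniqueness theorems \cite{TY,Im} is a comparison principle, and we use it as such.
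Lagrangians of phase $\ge\ph$ play the role of subsolutions, and the Perron solution is the truncation for the $t$-structure they generate.
This exists for formal reasons. The work is to show that it has finite mass.
For this we construct a stability condition, with a continuum of Harder--Narasimhan factors, on compactly supported sheaves in $\C^n.$
The induction on $n$ is a local analogue of Liu's construction \cite{Liu} on a product with a curve, which starts from the heart of Abramovich and Polishchuk \cite{AP}.
Lemma \ref{gen} (iii) is an analogue of the Bayer property used by Chunyi Li \cite{CLi}.
The passage from torsion objects to $\cF(X)$ follows the pattern of Langton's theorem \cite{La}, of which an abstract form is given in \cite{HKKP}.
\end{rem}

In \S\ref{sec2} we collect the sheaf theory we need.
In \S\ref{sec3} we prove the stability theorem in $\C^n,$ and in \S\ref{sec4} its behaviour under symplectic maps.
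In \S\ref{sec5} we define branes, phases and currents on $X.$
In \S\ref{sec6} we prove the regularity theorems, and in \S\ref{sec7} the results above.

\section{Tamarkin Categories}\label{sec2}
Let $M$ be a manifold and $(t,\tau)$ the coordinates on $T^*\R.$
The Tamarkin category $\cT(M)$ is the stable $\infty$-category of complexes of sheaves of $\k$-vector spaces on $M\times\R,$ modulo those microsupported in $\{\tau\le0\}.$
We identify it with the left orthogonal of the latter.
The {\it support} $\supp A\subset T^*M$ is the closure of the set of $(x,-\xi/\tau)$ with $(x,t,\xi,\tau)$ in the microsupport and $\tau>0.$
Put $e^f:=\k_{\{t\ge f(x)\}},$ which is supported on the graph of $df,$ and let $A\ot e^f$ be the image of $A$ under $t\mapsto t+f(x).$
Put $T_cA:=A\ot e^c.$

For $c\ge0$ there is a natural map $\io_c:A\to T_cA,$ and we write $A/c:=\Cone(T_{-c}A\to A).$
We call $A$ {\it $c$-torsion} if $\io_c=0,$ in which case $A/c\cong A\oplus T_{-c}A[1].$
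Two objects are {\it $\de$-close} if there are maps $A\to T_\de B$ and $B\to T_\de A$ whose composites are $\io_{2\de}.$
Convergence of objects refers to this distance.
We use the following standard facts, for which see \cite{KS,Tam,GKS,AI,Kuo,KSZ}.

\begin{itemize}
\item[\bf(T1)]
The objects supported in a closed set form a presentable subcategory, closed under limits and colimits.
The objects of $\cT(M\times N)$ supported in $K\times T^*N$ are the sheaves on $N$ with values in the objects supported in $K.$
Also $\colim_{c\to\infty}T_cA=0$ and $\colim_{c\downarrow0}T_{-c}A=A.$

\item[\bf(T2)]
Let $h$ be a Hamiltonian, possibly time-dependent.
Suppose that its flow is complete and $\supp dh$ is proper over $M,$ or that $M=\R^n$ and $h$ is a polynomial of degree $\le2.$
Then $A$ extends uniquely to an object over $M\times[0,1]$ on whose support the momentum conjugate to time is $h.$
Its time-one slice $\Ph^hA$ defines an autoequivalence, which moves supports by the flow and respects composition of isotopies.
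It depends only on $h$ near the trajectories of $\supp A,$ so every complete flow acts on compactly supported objects, and $\Ph^{f(x)}A=A\ot e^f.$
For $u\le v$ there are transitive continuation maps $\Ph^u\to\Ph^v,$ equal to $\io_{v-u}$ if $v-u$ is constant.
So $\Ph^uA,\Ph^vA$ are $\de$-close if $|u-v|\le\de.$
For $h\ge0$ the object
\[C_hA:=\Cone(A\to\Ph^hA)\]
is supported in $\supp h$ and is $2\sup h$-torsion.
The cone $C_{u,v}A$ of $\Ph^uA\to\Ph^vA$ is $\Ph^uC_kA,$ where $k$ is $v-u$ composed with the flow of $u.$

\item[\bf(T3)]
Let $N\subset\R^m$ be convex of diameter $\ep,$ and let the momenta along $N$ be at most $r$ on the support of $A\in\cT(M\times N).$
Then $A$ is non-characteristic for submanifolds of $N,$ and is naturally $r\ep$-close to the constant family on any one of its slices.

\item[\bf(T4)] (\cite{Chiu}, \cite[\S6.1]{KSZ})
For a family $G_s$ over an interval $J$ put $\int_JG_s:=\mathrm{pr}_!(G\ot\k_{J^\circ})[1].$
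For autonomous $H$ as in (T2), the functor $L_HA:=\int_{[0,\infty)}\Ph^{sH}A$ is left adjoint to the inclusion of the objects supported in $\{H\le0\}.$
If $H\ge0$ it is $\colim_s\Ph^{sH}A.$

\item[\bf(T5)] (\cite[Proposition 5.1.1]{KS}, \cite[\S3]{GV})
If $\supp A$ meets an open set $U\subset T^*\R^n$ then $\Hom(P,A)\ne0$ for some shift $P$ of a lens $\k_{\{f_0\le t<f_1\}}$ with compact support in $U.$
By approximation we may take $P$ semialgebraic.
\end{itemize}

Applying (T4) to a cut-off function $h$ and to $1-h$ shows that objects with disjoint supports, one of them compact, are orthogonal in both directions.
It shows also that an object splits if its support does, and that if $C_hA=0$ then $h=0$ on $\supp A.$
By displacing a ball we see that objects supported in a ball of radius $r$ are $O(r^2)$-torsion.
The last formula of (T1) and the Milnor sequence give:
\begin{equation}\label{almost}
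\text{if every $\io_\ep$ kills $\Hom(A,T_cB[j])$ for all $c$ and all $j\le0,$ these groups vanish.}
\end{equation}

Let $\cT_n\subset\cT(\R^n)$ consist of the objects with compact support in $T^*\R^n=\C^n,$ where $z=x+ip.$
Let $\cT_0$ consist of the torsion objects of $\cT(\mathrm{pt}).$
Filtered systems in $\cT_n$ are always taken to be supported in one compact set.
When we slice, $x$ and $p$ denote the last coordinates: we write $A_x\in\cT_{n-1}$ for the restriction to $x_n=x,$ and $A^p:=\mathrm{pr}_!(A\ot e^{-px_n})\in\cT_{n-1}.$
The family $p\mapsto A^p$ is the Fourier transform of $A.$
It is the image of $A$ under the rotation of $z_n$ through $-\frac\pi2.$
The rotation through $\pi$ is therefore the reflection $x_n\mapsto-x_n$ followed by $[1].$

Suppose given a $t$-structure on $\cT_n$ invariant under all $T_c.$
A {\it length function} on its heart is an additive $T_c$-invariant function $\ell$ with values in $[0,\infty]$ such that $\ell(A)=\sup_\ep\ell(\im\io_\ep).$
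Put $\ell^+(A):=\sum_j\ell(H^jA)$ and, if this is finite, $\chi(A):=\sum_j(-1)^j\ell(H^jA).$
If $A,B$ are $\de$-close then the image of $\io_{2\de}$ on $H^jA$ is a subquotient of $T_\de H^jB.$
So each $\ell(H^jA)$ is lower semicontinuous in $A,$ and when $\ell^+(A),\ell^+(B)$ are finite we have
\begin{equation}\label{cont}
|\chi(A)-\chi(B)|\le\ell^+(A/2\de)+\ell^+(B/2\de),\qquad\lim_{\ep\to0}\ell^+(A/\ep)=0.
\end{equation}

\begin{dfn}
On $\cT_0$ let $H^j$ be the cohomology sheaf of degree $j-1,$ and let $\ell$ be the integral over $t$ of the dimension of the stalk. Thus $e^0/c$ lies in the heart and has length $c.$
Put $\|A\|:=\ell^+(A)$ and $Z(A):=\chi(A)$ on $\cT_0,$ and on $\cT_n$ put
\[\|A\|:=\int\|A_x\|\,dx+\int\|A^p\|\,dp,\qquad Z(A):=\int Z(A_x)\,dx+i\int Z(A^p)\,dp.\]
We say that $A$ is {\it trace class} if it is a bounded complex with $\|A\|<\infty,$ and write $\cT_n^1$ for the category of these.
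If also $\|A/\de\|=O(\de)$ we say that $A$ has {\it finite mass.}
We put $\deg_\ph A:=\Im(e^{-i\ph}Z(A)).$
\end{dfn}
The norm is subadditive and $Z$ is additive in exact triangles.
Both are symmetric in the coordinates and invariant under {\it translations,} by which we mean the flows of affine Hamiltonians, including $T_c.$
The norm is lower semicontinuous, and \eqref{cont} holds with $Z$ and $\|\cdot\|$ in place of $\chi$ and $\ell^+.$
By monotone convergence, if $A$ is a filtered colimit of objects $A_i$ then
\begin{equation}\label{fatou}
\text{$\|A\|\le m$ if each $A_i\to A$ factors through an object of norm $\le m.$}
\end{equation}
Semialgebraic constructible objects of $\cT_n$ have finite mass, and linear symplectic maps preserve this class.
The constants in $\ls$ depend only on $n,$ on the stated angles, on bounds for the degrees or phases of the objects, and from \S\ref{sec5} onwards on $X.$
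They do not depend on supports.

Call $P$ {\it almost compact} if for every filtered system $A_i$ the kernel and cokernel of $\colim\Hom(P,A_i)\to\Hom(P,\colim A_i)$ are killed by every $\io_\ep.$

\begin{lem}\label{basic}
{\bf(i)} If $A\in\cT_n$ is supported in a ball of radius $r$ and is not $\de$-torsion then $\de^{n+1}r^{-n}\ls\|A\|.$
\\{\bf(ii)} Trace class objects are almost compact in $\cT_n.$
\\{\bf(iii)} An object of $\cT_n$ supported in a bounded open set $U$ is a filtered colimit of semialgebraic objects supported in $U.$
\end{lem}
\begin{proof}
Write $A(y)\in\cT_0$ for the slice at $y\in\R^n,$ and cut $\R^n$ into the open faces $\si$ of a fine cubical grid.
By (T3), $A$ has a filtration in $n+1$ steps whose quotients are finite sums of objects close to $A(y_\si)\boxtimes\k_\si,$ with $y_\si\in\si.$
So in (i) some $A(y)$ is not $\de/(n+2)$-torsion.
By (T3) the slices then have norm $\gtrsim\de$ on a ball of radius $\gtrsim\de/r,$ which proves (i).

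In (ii) each $A(y_\si)$ is a limit of finite sums $M$ of shifts of objects $\k_{[a,b)},$ and these are almost compact in $\cT(\mathrm{pt}).$
By (T3), $\Hom(M\boxtimes\k_\si,B)$ is naturally close to a shift of $\Hom(M,B(y_\si)),$ and slicing commutes with colimits. This proves (ii).

In (iii) let $A'$ be the colimit over all maps to $A$ from semialgebraic objects supported in $U,$ and let $G$ be the cone of $A'\to A.$
By (ii) and \eqref{almost}, $G$ is right orthogonal to all such objects and hence to $A'.$
By (T5) it is supported off $U,$ so it is right orthogonal to $A$ too. Thus $G=0.$
\end{proof}

The next lemma plays the part of the Riemann--Roch formula on a curve.
\begin{lem}\label{RR}
Suppose given a $t$-structure and a length function on $\cT_{n-1}.$
Let $A\in\cT_n$ have $\ell^+(A_x)$ and $\ell^+(A^p)$ integrable, and put $B:=A\ot e^{g(x_n)}$ with $g$ smooth. Then
\begin{align}
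\label{RR1}\int\ell^+(B^p)\,dp&\le\int\ell^+(A^p)\,dp+\int|g''(x)|\,\ell^+(A_x)\,dx,\\
\label{RR2}\int\chi(B^p)\,dp&=\int\chi(A^p)\,dp+\int g''(x)\chi(A_x)\,dx.
\end{align}
\end{lem}
\begin{proof}
Take first $g=\max(0,rx)$ with $r>0,$ so that $g''$ is a point mass.
With $q_j:=q+jr$ there is an exact sequence of sheaves
\[0\to e^{\min(q_{-N}x,\,q_Nx)}\to\bigoplus_{j=-N}^Ne^{q_jx}\to\bigoplus_{j=-N}^{N-1}e^{q_jx+g}\to0.\]
Tensor it with $A$ and apply $\mathrm{pr}_!.$
For large $N$ the slopes $q_{\pm N}$ exceed the momenta of $A,$ and by the microlocal Morse lemma the first term becomes $A_0[-1].$
So there is an exact triangle $\bigoplus A^{-q_j}\to\bigoplus B^{-q_j}\to A_0.$
Integrating over $q\in[0,r]$ proves both formulae for this $g,$ and also for $-g.$
They hold therefore for piecewise linear functions with kinks at points where $\ell^+(A_x)<\infty.$

For smooth $g$ take piecewise linear $g_m\to g$ with kinks on a translate of $\frac1m\Z.$
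For almost every translate and along a subsequence, the resulting Riemann sums converge for $\chi(A_x),$ for $\ell^+(A_x),$ and for $\ell^+(A_x/\de)$ with $\de$ rational.
Lower semicontinuity gives \eqref{RR1}.
By \eqref{cont}, and \eqref{RR1} applied to $A/\de,$ the error in \eqref{RR2} is at most a constant times $\int\ell^+(A^p/\de)\,dp+\int\ell^+(A_x/\de)\,dx.$ This tends to $0$ with $\de.$
\end{proof}

Shears and the Fourier transform generate $SL_2(\R).$
Slicing the other variables and applying Lemma \ref{RR} with $n=1$ gives:
\begin{cor}\label{SL2}
The action of $SL_2(\R)$ on any one coordinate preserves $\cT_n^1$ and changes norms by a locally bounded factor.
The integrals of $\chi$ over the $x$-slices and the $p$-slices transform like $dx$ and $dp.$
In particular, the rotation through $s$ multiplies $Z$ by $e^{is}.$
\end{cor}

\section{Stability Theorem in $\C^n$}\label{sec3}
We write $t$-structures as $(D^{\ge},D^<)$ with $\Hom(D^\ge,D^<)=0$ and $D^\ge[1]\subset D^\ge.$
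Given a family of them indexed by $\ph\in\R$ we put $D^{[a,b)}:=D^{\ge a}\cap D^{<b}.$
We write $\tau_{\ge\ph},\tau_{<\ph}$ for the truncations, $\cH_\ph$ for the heart and $H^j_\ph$ for the cohomology functors.

\begin{thm}\label{flat}
For $n\ge1$ there are translation-invariant $t$-structures $(D^{\ge\ph},D^{<\ph})$ on $\cT^1_n$ with the following properties.
\begin{itemize}
\item[\bf(i)] $D^{\ge\ph}$ decreases as $\ph$ increases, and $D^{\ge\ph+\pi}=D^{\ge\ph}[1].$ Rotating any one coordinate through $s$ takes $D^{\ge\ph}$ to $D^{\ge\ph+s}.$
\item[\bf(ii)] An object with cohomology sheaves in degrees $\le-1$ lies in $D^{\ge-n\pi/2},$ and one with cohomology sheaves in degrees $\ge-1$ lies in $D^{<n\pi/2}.$
Conversely, the degrees of the objects of $D^{[a,b)}$ are bounded in terms of $a,b.$
\item[\bf(iii)] $\|\tau_{\ge\ph}A\|\ls\|A\|.$
\item[\bf(iv)] $\deg_\ph\ge0$ on $\cH_\ph,$ and $\|A\|\ls|Z(A)|$ for $A\in D^{[\ph,\ph+\pi/4)}.$
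\end{itemize}
\end{thm}
It follows by subdividing that for $b-a<\pi$ and $A\in D^{[a,b)}$ the number $Z(A)$ lies in the sector with arguments $[a,b],$ and $\|A\|\ls|Z(A)|.$

We need two lemmas first.
A set of trace class objects, closed under all $T_c,$ generates under colimits and extensions the class $D^\ge$ of a $t$-structure on the whole of $\cT(\R^n)$ \cite[Proposition 1.4.4.11]{Lur}.
We extend $t$-structures on trace class objects in this way.
By \eqref{almost}, a limit of a convergent sequence in $D^\ge$ or in $D^<$ lies in the same class.

\begin{lem}\label{gen}
For such a $t$-structure the following hold.
\begin{itemize}
\item[\bf(i)] If $G_s$ is a family as in {\rm(T3)} over a compact interval $J,$ with all $G_s\in D^\ge,$ then $\int_JG_s\in D^\ge.$
\item[\bf(ii)] If $H$ is a polynomial of degree $\le2$ and $\Ph^{sH}D^\ge\subset D^\ge$ for $s\ge0,$ then the truncations preserve the condition of being supported in $\{H\le0\}.$
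\item[\bf(iii)] If the $t$-structure is translation invariant and $h$ is a sum of convex functions of linear forms on $\C^n,$ with bounded second derivatives, then $\Ph^h$ preserves $D^\ge\cap\cT_n.$
\end{itemize}
\end{lem}
\begin{proof}
(i) Subdivide $J$ at points $s_i$ into short intervals $J_i.$
Then $\int_JG_s$ is an extension of $\bigoplus G_{s_i}[1]$ and $\bigoplus\int_{J_i}G_s,$ and the latter is as close as we like to a sum of slices. Apply \eqref{almost}.

(ii) By (i) the functor $L_H$ takes the generators, and hence all of $D^\ge,$ into $D^\ge.$
Let $A$ be supported in $\{H\le0\}$ and $S:=\tau_\ge A.$
The map $L_HS\to A$ lifts to $S.$ So $S$ is a retract of $L_HS$ and is supported in $\{H\le0\}.$

(iii) We have $A\ot e^{\max(0,rx_n)}=\int_{[0,r]}A\ot e^{sx_n},$ so by (i) this operation preserves $D^\ge\cap\cT_n.$
Composing and passing to a limit gives the result for $h=g(x_n)$ with $g$ convex.
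The same holds with any linear form in place of $x_n,$ by a linear change of coordinates.
Finally, by (T2) we have the Trotter formula $\Ph^{h+k}A=\lim_N(\Ph^{h/N}\Ph^{k/N})^NA.$
\end{proof}

For $h=\int\hat h(\xi)e^{i\xi\cdot z}d\xi$ smooth and compactly supported put $[h]:=\int|\xi|^2|\hat h|\,d\xi,$ taking the supremum over time if $h$ depends on it.
This is unchanged when $h(z)$ is replaced by $r^2h(z/r).$
For quadratic $h$ let $[h]$ be the norm of its Hessian.
A functor {\it moves phases by at most $\alpha$} if it takes $D^{\ge\ph}$ into $D^{\ge\ph-\alpha}$ and $D^{<\ph}$ into $D^{<\ph+\alpha}$ for all $\ph.$

\begin{lem}\label{big}
Suppose that Theorem \ref{flat} holds for a given $n.$
Then its $t$-structures extend to $\cT_n,$ with {\rm(i)} and the last part of {\rm(ii)} still valid, and the following hold.
\begin{itemize}
\item[\bf(a)] The truncations preserve support in a compact convex set, and commute with filtered colimits.
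\item[\bf(b)] $\Ph^h$ moves phases by at most $n[h].$
\item[\bf(c)] $\deg_\ph$ extends to a length function $\ell_\ph$ on the heart $\cH_\ph\subset\cT_n.$
\item[\bf(d)] Given $r,\de>0$ there is $\ep>0$ such that every $A\in\cH_\ph$ supported in a ball of radius $r$ with $\ell_\ph(A)<\ep$ is $\de$-torsion. In particular $\ell_\ph(A)=0$ only if $A=0.$
\item[\bf(e)] If $\ph-\ps\notin\pi\Z$ then $\|A\|\ls\ell^+_\ph(A)+\ell^+_\ps(A)\ls\|A\|$ for every $A\in D^{[a,b)},$ trace class or not.
\end{itemize}
\end{lem}
\begin{proof}
(a) The first claim is Lemma \ref{gen} (ii) with $H$ affine.
By Lemma \ref{basic} (ii) and \eqref{almost}, $D^{<\ph}$ is closed under filtered colimits, which gives the second.
By Lemma \ref{basic} (iii) every object of $D^{[a,b)}$ is then a filtered colimit of trace class objects of $D^{[a,b)}.$ This bounds its degrees.

(b) Put $q:=\frac12[h]|z|^2.$ By the Fourier integral, $q\pm h$ are limits of Hamiltonians as in Lemma \ref{gen} (iii).
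The flow of $-q$ lowers phases by exactly $n[h].$ Apply the Trotter formula to $\pm h=(q\pm h)-q.$

(c) We use the standard way of extending a length; compare \cite{NR}.
Write $A=\colim A_i$ with $A_i\in\cH_\ph$ trace class, let $A_{ij}$ be the image of $A_i\to A_j,$ and put $\ell_\ph(A):=\sup_i\inf_j\deg_\ph A_{ij}.$
If $P\in\cH_\ph$ is trace class, composing a map out of $P$ with $\io_\ep$ lowers the degree of its image by $O(\|P/\ep\|),$ which tends to $0.$
So by almost compactness $\ell_\ph(A)$ is the supremum, over all such $P\to A,$ of the infimum of $\deg_\ph\im(P\to P')$ over its factorizations through trace class $P'.$
Thus $\ell_\ph$ is well defined, extends $\deg_\ph$ and satisfies $\ell_\ph(A)=\sup_\ep\ell_\ph(\im\io_\ep).$
A short exact sequence is a filtered colimit of trace class ones $A_i\to B_i\to C_i,$ and
\[\deg_\ph A_{ij}+\deg_\ph C_{ij}\le\deg_\ph B_{ij},\qquad\deg_\ph B_{ik}\le\deg_\ph C_{ij}+\deg_\ph A_{jk}.\]
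So $\ell_\ph$ is additive.

(d) Let $R_\eta$ rotate $z_1$ through $\eta.$
If $A\in D^{[a,a+\eta)}$ then $\Hom(R_\eta A,T_cA)=0$ for all $c,$ while $R_\eta A$ is close to $A.$ So
\begin{equation}\label{thin}
\text{an object of $D^{[a,a+\eta)}$ supported in $\{|z_1|\le r\}$ is $O(\eta r^2)$-torsion.}
\end{equation}
Cut a trace class $A\in\cH_\ph$ at the phases $\ph+\eta$ and $\ph+\pi-\eta.$
Apply \eqref{thin} to the outer pieces, and Lemma \ref{basic} (i) to the middle one, whose norm is $O(\eta^{-1}\deg_\ph A).$
For general $A$ apply this to the $A_{ij}.$

(e) The second inequality follows from Theorem \ref{flat} (iii).
For the first, cut $A$ into pieces with phases in short closed intervals, each avoiding $\ph+\pi\Z$ or $\ps+\pi\Z.$
A piece $A'$ of the first kind is, after a shift, a subquotient of some $H^j_\ph A.$
Choose the $A'_i,$ and hence the $A'_{ij},$ in the same range of phases as $A'.$
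Then $\|A'_{ij}\|\ls\deg_\ph A'_{ij},$ so $\|A'\|\ls\ell_\ph(A')$ by \eqref{fatou}.
\end{proof}

The proof of Theorem \ref{flat} is by induction on $n$ and takes five steps.

\begin{proof}[Step 1: the case $n=1$]
Let $D^{\ge-\pi/2}$ consist of the objects with cohomology sheaves in degrees $\le-1.$
The usual truncation $S\to A\to Q$ preserves the condition that the microsupport lies in a cone $|\xi|\le r\tau,$ the support in $x,$ and torsion. So it preserves $\cT_1.$
The cohomology of $S_x$ injects into that of $A_x.$
So does that of $S^p$ into that of $A^p,$ because $S^p$ lies in degrees $\le0$ and $Q^p$ in degrees $\ge0.$
Thus $\|S\|\le\|A\|.$

Define the other $D^{\ge\ph}$ by rotation.
They are nested by Lemma \ref{gen} (iii), and (i)--(iii) follow.
On $\cH_{-\pi/2}$ we have $\deg_{-\pi/2}A=\int\|A_x\|\,dx.$
An object of $D^{[\ph,\ph+\pi/4)}$ lies in both $\cH_\ph$ and $\cH_{\ph-\pi/2},$ so one of its rotations has norm at most $2|Z(A)|.$
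With Corollary \ref{SL2} this gives (iv).
\end{proof}

\begin{proof}[Step 2: maximizing the degree]
Now let $n\ge2$ and assume the theorem for $n-1.$
Fix $\ph$ and put $\ps:=\ph-\frac\pi2.$
Fix also a closed polydisc $K\subset\C^{n-1}$ centred at $0,$ and $r>0.$

Regard the objects supported in $K\times\C$ as sheaves on the $x$-line.
The sheaves $P\boxtimes\k_U,$ with $P\in D^{\ge\ps}$ and $U$ open, generate a $t$-structure. Its other class consists of the sheaves with all sections in $D^{<\ps}.$
By Lemma \ref{big} (a) the functors $A\mapsto A_x$ are $t$-exact, so they detect this $t$-structure. We call it {\it slicewise.}
The functor $\mathrm{pr}_!$ is left $t$-exact, and by looking at the generators we see that it has amplitude $[0,1].$
So $L_H$ is right $t$-exact for $H=\pm p-r.$ As in Lemma \ref{gen} (ii), the slicewise truncations then preserve the condition $|p|\le r$ on supports.

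Let $\cA$ be the abelian category of objects supported in $K\times\{|p|\le r\}$ with all $A_x\in\cH_\ps.$ Put
\[d^j(A):=\int\ell_\ph(H^j_\ph A_x)\,dx+\int\ell_\ps(H^j_\ps A^p)\,dp,\qquad\rk A:=\int\ell_\ps(A_x)\,dx.\]
On $\cA$ only $j=0,1$ occur, and a short exact sequence gives a six-term sequence for each slice.
So $d^0$ does not increase on passing to a subobject, nor $d^1$ on passing to a quotient.
Call $A\in\cA$ {\it finite} if it has compact support and $d^0,d^1,\rk$ are finite.
The finite objects are closed under kernels, cokernels and extensions, and $\deg:=d^0-d^1$ is additive on them.
Call a finite object {\it positive} if all its finite quotients have $\deg\ge0,$ and {\it negative} if all its nonzero finite subobjects have $\deg<0.$

We claim that every finite $A$ has a finite subobject $S$ which maximizes $\deg$ and is contained in no other maximizer.
The supremum $m$ of the degrees of finite subobjects is at most $d^0(A).$
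The defect $e:=m-\deg\ge0$ satisfies
\[e(S+S')+e(S\cap S')=e(S)+e(S').\]
Put $\varrho:=\lim_{\ep\to0}\sup\{\rk S:e(S)\le\ep\},$ and choose $S_j$ with $e(S_j)\to0$ and $\rk S_j\to\varrho.$
Then $e(S_j+S_k)\to0,$ so $(S_j+S_k)/S_j$ has rank tending to $0$ as $j,k\to\infty.$
By Lemma \ref{big} (d) and (T3) its order of torsion tends to $0$ too.

Write $\io_\de S$ for the image of $T_{-\de}S\to S.$
Passing to a subsequence, we have $\io_{\de_j}S_j\subset S_{j+1}$ and $\io_{\de_j}S_{j+1}\subset S_j$ with $\sum\de_j<\infty.$
Put $\ep_j:=\sum_{k\ge j}\de_k$ and $S:=\bigcup_j\io_{\ep_j}S_j.$
Then $\io_{\ep_j}S_j\subset S$ and $\io_{\ep_j}S\subset S_j.$
Lower semicontinuity gives $d^1(S)\le\liminf d^1(S_j).$
For each slice, $H^0$ of $S_j$ and $H^0$ of $S$ are subobjects of $H^0$ of $A,$ whose lengths differ by at most the length of the kernel of $\io_{\ep_j}$ on the latter.
So $d^0(S_j)\to d^0(S)$ by dominated convergence, and similarly $\rk S_j\to\rk S.$
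Thus $S$ is finite, $\deg S=m$ and $\rk S=\varrho.$
A larger maximizer would have rank $>\varrho,$ which is impossible. This proves the claim.

Clearly $S$ is positive and $A/S$ negative. So the positive and negative objects form a torsion pair.
\end{proof}

\begin{proof}[Step 3: the $t$-structure]
Consider the objects $A$ with finitely many nonzero slicewise cohomology objects $A^{(j)},$ all finite.
Let $D^{\ge\ph}$ consist of those with $A^{(j)}=0$ for $j>0$ and $A^{(0)}$ positive.
Let $D^{<\ph}$ consist of those with $A^{(j)}=0$ for $j<0$ and $A^{(0)}$ negative.
This is the tilted $t$-structure, and $D^{\ge\ph+\pi}=D^{\ge\ph}[1].$
Since $d^j(A)=d^0(A^{(j)})+d^1(A^{(j-1)}),$ every trace class $A$ supported in $K\times\{|p|\le r\}$ belongs to this category, and
\[\deg_\ph A=\sum(-1)^jd^j(A)=\sum(-1)^j\deg A^{(j)}.\]
So $\deg_\ph\ge0$ on the trace class objects of the heart.

Finite objects with $d^1=0$ are positive, and those with $d^0=0$ are negative by Lemma \ref{big} (d). Hence
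\begin{equation}\label{in}
\begin{aligned}
&\text{if all $A_x\in D^{\ge\ph}$ and all $A^p\in D^{\ge\ps}$ then $A\in D^{\ge\ph};$}\\
&\text{if all $A_x\in D^{<\ph}$ and all $A^p\in D^{<\ps}$ then $A\in D^{<\ph}.$}
\end{aligned}
\end{equation}
In the other direction we claim that
\begin{equation}\label{out}
\begin{aligned}
&\text{if $S\in D^{\ge\ph}$ then $S_x\in D^{\ge\ph-\pi/2}$ and $S^p\in D^{\ge\ph-\pi};$}\\
&\text{if $Q\in D^{<\ph}$ then $Q_x\in D^{<\ph+\pi/2}$ and $Q^p\in D^{<\ph}.$}
\end{aligned}
\end{equation}
Only the $p$-slices of positive $S$ and negative $Q$ need proof.
Put $P:=\tau_{\ge\ph}Q^p,$ which lies in $\cH_\ps.$
By adjunction there is a map $P\boxtimes e^{px}\to Q$ in $\cA.$
The $x$-slices of its source lie in $D^{\ge\ph},$ and its momentum slices vanish except at $p.$
So the image has $d^1=0.$ As $Q$ is negative the image is zero, and so $P=0.$
Dually, put $P[-1]:=\tau_{<\ph-\pi}S^p,$ so that $P\in D^{[\ps,\ph)}.$
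The adjoint map $S\to P\boxtimes e^{px}$ has image with $d^0=0,$ so it vanishes and $P=0.$

Now let $S\to A\to Q$ be the truncation of a trace class $A.$
Since $d^1(S^{(0)})\le d^0(S^{(0)})\le d^0(A^{(0)}),$ we have
\[\int\ell^+_\ph(S_x)\,dx+\int\ell^+_\ps(S^p)\,dp=\sum d^j(S)\le2\sum d^j(A)\ls\|A\|.\]
By \eqref{out} the maps $H^j_\ps S_x\to H^j_\ps A_x$ and $H^j_\ph S^p\to H^j_\ph A^p$ are injective for all $j.$
So the same bound holds with $\ph,\ps$ exchanged.
By Lemma \ref{big} (e) we get $\|S\|\ls\|A\|.$
The $t$-structure therefore restricts to trace class objects, and (iii) holds.
Part (ii) follows from the case $n-1$ applied to the $x$-slices.
\end{proof}

\begin{proof}[Step 4: monotonicity and independence of $K,r$]
By \eqref{in} and \eqref{out} we have $D^{\ge\ph'}\subset D^{\ge\ph}$ whenever $\ph'\ge\ph+\frac\pi2.$
Suppose $\ph<\ph'<\ph+\frac\pi2,$ and let $I\in D^{\ge\ph'}\cap D^{<\ph}.$
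Then $I\in\cH_{\ph'}$ and $I[1]\in\cH_\ph,$ so $Z(I)$ lies in the sector $[\ph+\pi,\ph'+\pi].$
But by \eqref{out} and the case $n-1$ it lies in the sector $[\ph'-\frac\pi2,\ph+\frac\pi2],$ and is nonzero unless $I=0.$ So $I=0.$

Given $A\in D^{\ge\ph'}$ put $Q:=\tau_{<\ph}A$ and $I:=\tau_{\ge\ph'}Q.$
Then $I$ is an extension of $Q$ and an object of $D^{<\ph'-\pi}\subset D^{<\ph},$ so $I=0.$
The map $A\to Q$ factors through $I,$ so $Q=0.$ The $t$-structures are thus nested.

For $j<n$ the rotation of $z_j$ through $s$ preserves $K.$ By construction it takes $D^{\ge\ph}$ to $D^{\ge\ph+s},$ which for $s\ge0$ is contained in $D^{\ge\ph}.$
Translations in $x$ also preserve $D^{\ge\ph}.$
Apply Lemma \ref{gen} (ii) with $H=|z_j|^2-c$ and $H=\pm p-c.$
It shows that the truncations for $(K,r)$ preserve the support condition for any smaller pair.
Being positive or negative for the larger pair implies the same for the smaller.
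So the $t$-structures are compatible, and together they define $t$-structures on $\cT^1_n.$
These are invariant under all translations and under $x_n\mapsto-x_n.$
\end{proof}

\begin{proof}[Step 5: rotating the last coordinate]
Let $R_s$ rotate $z_n$ through $s,$ and put $E(\ph,s):=R_sD^{\ge\ph}.$
This decreases in $\ph,$ and by Lemma \ref{gen} (iii) in $s.$
We have $E(\ph,s+\pi)=E(\ph+\pi,s),$ and by Corollary \ref{SL2} we have $\deg_{\ph+s}\ge0$ on the heart of $E(\ph,s).$
We claim that
\begin{equation}\label{robust}
\text{if $R_uA\in\cH_\ph$ for all $|u|\le\beta$ then }\ \beta\int\ell^+_{\ph-\pi/2}(A_x)\,dx\le\deg_\ph A.
\end{equation}
The quadratic forms $\beta(|z_n|^2\pm x^2)$ are nonnegative.
So by Lemma \ref{gen} (iii) and the Trotter formula, both $A\ot e^{\pm\beta x^2/2}$ lie in $\cH_\ph.$
These shears are slicewise exact, and by Lemma \ref{RR} they add $\pm\beta\rk$ to the degree of a finite object.
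The object $A^{(0)}$ stays positive and $A^{(-1)}$ stays negative.
So $\deg A^{(0)}\ge\beta\rk A^{(0)}$ and $-\deg A^{(-1)}\ge\beta\rk A^{(-1)},$ and the sum of these is \eqref{robust}.

Next we show that $E_1:=E(\ph_1,s_1)$ is contained in $E_2:=E(\ph_2,s_2)$ if $\ph_1+s_1>\ph_2+s_2.$
We may suppose that the parameters are close and that $\ph_1-\ph_2,$ $s_1-s_2$ have opposite signs.
Then $E_2[1]\subset E_1.$ So for $A\in E_1$ the truncation $I$ of $A$ right orthogonal to $E_2$ lies in $E_1$ too.
It follows that $I$ lies in the heart of $E(\ph,s)$ for all $(\ph,s)$ in a rectangle, namely
\[[\ph_2,\ph_1]\times[s_2-\pi,s_1]\ \text{ if }\ph_1>\ph_2,\qquad[\ph_2-\pi,\ph_1]\times[s_2,s_1]\ \text{ if }s_1>s_2.\]
On this rectangle $\ph+s$ ranges over an interval longer than $\pi,$ so $Z(I)=0.$
By \eqref{robust} at an interior point, $I=0.$

If now $A\in R_sD^{\ge\ph}$ then $\tau_{<\ph+s}A\in D^{[\ph+s-\eta,\ph+s)}$ for every $\eta>0.$
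This object vanishes by \eqref{thin}, whose proof uses only the rotation of $z_1.$
The same holds for $-s,$ so $R_sD^{\ge\ph}=D^{\ge\ph+s}.$ This completes (i).

Finally let $A\in D^{[a,a+\pi/4)}.$
Then \eqref{robust} applies with $\beta=\frac\pi8$ at $\ph=a-\frac\pi8$ and at $\ph=a-\frac{5\pi}8.$
By Lemma \ref{big} (e) we get $\int\|A_x\|\,dx\ls|Z(A)|.$
The same estimate for $R_{-\pi/2}A$ bounds the $p$-slices. This proves (iv).
\end{proof}

\section{Covariance Theorems}\label{sec4}
The following estimates will be used repeatedly.
\begin{lem}\label{K}
Let $A\to B\to E$ be an exact triangle in $\cT_n$ with $E$ trace class.
\begin{itemize}
\item[\bf(i)] If $A\in D^{<a}$ and $B\in D^{\ge b}$ with $a<b,$ then $B$ is trace class and $\|B\|\ls\|E\|.$
\item[\bf(ii)] If $A\in D^{<\ph+\pi/8},$ $B\in D^{\ge\ph-\pi/8}$ and $B$ is trace class, then
$\|B\|\le C\Re(e^{-i\ph}Z(B))+C'\|E\|.$
\end{itemize}
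Also, the truncations of an object of finite mass have finite mass.
\end{lem}
\begin{proof}
In (i) the maps $H^j_\ps B\to H^j_\ps E$ are injective for all $j$ and all $\ps\in[a,b],$ so Lemma \ref{big} (e) applies.
In (ii) we have $\|\tau_{\ge\ph+\pi/4}B\|\ls\|E\|$ by (i), and Theorem \ref{flat} (iv) bounds the rest of $B.$
For a truncation $S\to E\to Q$ apply (ii) to $Q[-1]/\de\to S/\de\to E/\de.$ As $Z(S/\de)=0$ we get $\|S/\de\|\ls\|E/\de\|.$
\end{proof}

Write $dx:=dx_1\wedge\dots\wedge dx_n$ and $dz:=dz_1\wedge\dots\wedge dz_n.$
Let $v(A)$ be the integral over $y\in\R^n$ of $\chi$ of the slice $A(y)\in\cT_0.$
\begin{thm}\label{lin}
An element $g$ of the universal cover of $U(n)$ takes $D^{\ge\ph}$ to $D^{\ge\ph+\arg\det g}.$
Linear symplectic maps preserve $\cT^1_n$ and change norms by a locally bounded factor.
There is an additive translation-invariant function $\ze$ on $\cT^1_n,$ with values in the real primitive $n$-vectors of $\C^n,$ such that
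\[\ze(gA)=g\ze(A),\qquad v(A)=\langle dx,\ze(A)\rangle,\qquad Z(A)=\langle dz,\ze(A)\rangle,\qquad|\ze(A)|\ls\|A\|.\]
\end{thm}
\begin{proof}
By Lemma \ref{big} (b) there is a connected open neighbourhood $\cN$ of $1$ in $Sp(2n,\R)$ whose elements move phases by less than $\frac\pi8.$
Let $\cG$ consist of the $A$ with $gA$ trace class for all $g\in\cN.$
It contains the semialgebraic objects and is closed under cones.
By Lemma \ref{K} (i) it is closed under the truncations for $g^{-1}D^{\ge\ph},$ $g\in\cN.$

Fix $A\in\cG.$ By Corollary \ref{SL2} the function $f(g):=v(gA)$ is defined on the connected open set $SL_2(\R)^n\cN.$
For a symmetric matrix $M$ let $g_M$ be the map $(x,p)\mapsto(x+Mp,p).$
The elements near a given $g$ are of the form $bg_Mg,$ where $b$ preserves the cotangent fibres as a foliation. Such a $b$ multiplies $v$ and $dx$ by the same factor.
By Corollary \ref{SL2} the function $M\mapsto f(g_Mg)$ is affine in the direction $e_n\ot e_n.$
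Conjugating by small linear changes of $x,$ we see that it is affine in the direction $u\ot u$ for all $u$ near $e_n.$
These directions span the symmetric matrices. So the function is a polynomial near $0,$ and is then affine in every rank one direction.

Such a polynomial is a linear combination of minors of $M$; compare \cite{BCO}.
Indeed these polynomials form a $GL_n$-module. Its highest weight vectors are products of leading principal minors, and a product of two or more is not affine in $M_{11}.$
The minors are the components of $g_M^*dx.$
So near $g$ we have $f(g')=\langle g'^*dx,\ze\rangle$ for a unique primitive $n$-vector $\ze=\ze(A),$ which by connectedness does not depend on $g.$
Summing over the partial Fourier transforms gives $Z(gA)=\langle g^*dz,\ze(A)\rangle$ for $g\in\cN.$

Let $g\in SU(n)\cap\cN$ and $A\in\cG\cap D^{\ge\ph},$ and put $I:=g^{-1}\tau_{<\ph}gA.$
Then $I\in\cH_\ph,$ $gI[1]\in\cH_\ph$ and $Z(gI)=Z(I).$ So $\deg_\ph I=0$ and $I=0.$
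Every object of $D^{\ge\ph}$ is a filtered colimit of objects of $\cG\cap D^{\ge\ph},$ and $\ell_\ph$ can be computed from presentations in $\cG.$
So the elements of $SU(n)$ near $1,$ and hence all of them, preserve $D^{\ge\ph}$ and $\ell_\ph.$
By Lemma \ref{big} (e) they change norms by a bounded factor.
As $SU(n)$ and $SL_2(\R)^n$ generate the symplectic group, we have $\cG=\cT^1_n$ and the argument above applies on the whole group.
\end{proof}

\begin{thm}\l@@@placeholder
\end{thm}
\addtocounter{thm}{-1}
\begin{thm}\label{nonlin}
If $A\in\cT^1_n$ and $[h]\le1$ then $\Ph^hA\in\cT^1_n,$ and
\[\|\Ph^hA\|\ls\|A\|,\qquad|\ze(\Ph^hA)-\ze(A)|\ls[h]\,\|A\|.\]
If $\xi$ is a linear form and $g$ a smooth function then $\xi\lrcorner\bigl(\ze(\Ph^{g\circ\xi}A)-\ze(A)\bigr)=0.$
\end{thm}
\begin{proof}
Consider first $g\circ\xi$ with $|\xi|=1.$ By Theorem \ref{lin} we may take $\xi=x_n.$
By Lemma \ref{RR} the object $A\ot e^g$ is trace class, and we claim that
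\begin{equation}\label{ridge}
\ze(A\ot e^g)-\ze(A)=\Bigl(\int g''(x)\ze(A_x)\,dx\Bigr)\wedge\frac\partial{\partial p_n}.
\end{equation}
It is enough to pair both sides with decomposable Lagrangian $n$-forms.
Each of these is $\beta\wedge dx_n$ or $\beta\wedge dp_n,$ with $\beta$ a form in the other variables, in some linear symplectic coordinates having the same $x_n.$
The slices in those coordinates differ from the $A_x$ by affine symplectic maps, so the paired identity follows from \eqref{RR2}.
This proves \eqref{ridge} and the last assertion. The right side of \eqref{ridge} is $O(\sup|g''|\,\|A\|).$

For general $h$ we may suppose, by subdividing, that $[h]$ is small and $A\in D^{[\ph,\ph+\pi/8)}.$
By the Fourier integral and the Trotter formula, $\Ph^hA$ is a limit of objects $A_N$ obtained from $A_0=A$ by steps $A_{j+1}=\Ph^{g_j\circ\xi_j}A_j$ with $|\xi_j|=1$ and $\sum\sup|g_j''|\le2[h].$
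As in Lemma \ref{big} (b), all the $A_j$ have phases in an interval of length $\frac\pi4.$
So $\|A_j\|\ls|Z(A_j)|,$ and by \eqref{ridge} we have $|Z(A_{j+1})|\le(1+C\sup|g_j''|)|Z(A_j)|.$
Thus $\|A_j\|\ls\|A\|$ and $|\ze(A_N)-\ze(A)|\ls[h]\,\|A\|.$
The first bound passes to the limit by lower semicontinuity.
The second does so by \eqref{cont}, because the first applied to $A/\de$ gives $\|A_N/\de\|\ls\|A/\de\|.$
\end{proof}

\section{Branes, Phases and Currents}\label{sec5}
From now on Hypothesis \ref{hyp} holds. Let $\lambda_0$ be the radial Liouville form on $\C^n.$
\begin{lem}\label{emb}
After changing $\lambda$ by an exact form, there is an embedding $(\varpi_1,w):X\to\C^n\times\R$ with $\varpi_1^*\lambda_0=\lambda+dw$ such that:
$\varpi_1^*dz$ and $\Om$ give homotopic trivializations of the canonical bundle;
and on a ball $B_0$ about the minimum of the Weinstein function, $w=0$ and $\varpi_1$ is a Darboux chart centred at $0.$
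\end{lem}
\begin{proof}
Make $\lambda$ radial near the minimum \cite[\S12.3]{CE} and choose a trivialization of $TX$ with determinant $\Om.$
We embed a neighbourhood of the skeleton in $X\times\R$ into $\C^n\times\R,$ preserving the contact forms, one handle at a time.
The core of a handle is an isotropic disc, already embedded near its boundary.
By the $h$-principle for isotropic immersions \cite[Chapter 16]{EM} the embedding extends to an isotropic immersion in the formal class given by the trivialization.
As the cores have dimension $\le n$ we may suppose it embedded and disjoint from the earlier cores.
It extends to a neighbourhood by the isotropic neighbourhood theorem.
Finally shrink $X$ into this neighbourhood by the Liouville flow, and rescale $\C^n\times\R.$
\end{proof}

For $\si\ge1$ let $z/\si$ be the image of $z\in X$ under the Liouville flow for time $-\log\si,$ and put $\varpi_\si(z):=\sqrt\si\,\varpi_1(z/\si).$
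With $(\si,s)$ the coordinates on $T^*\R$ and $\ep_1$ small, the map
\[j:X\times\{\si>1,\ |s|<2\ep_1\}\to\C^n\times T^*\R,\qquad j(z,\si,s):=(\varpi_\si(z),\si,s+w(z/\si))\]
is an embedding. It pulls $\lambda_0+s\,d\si$ back to $\lambda+s\,d\si+d(\si w(z/\si)),$ and over $B_0$ it is $\varpi_1\times\mathrm{id}.$
Let $\gamma$ be the U-shaped curve $\{\si=f'(s),\ |s|<\ep_1\},$ where $f'$ is even and strictly convex with minimum $2,$ and $f$ is unbounded at both ends.

Let $\cC\subset\cT(\R^{n+1})$ consist of the objects supported in the closed set $j(X\times\gamma).$
For $F\in\cC$ we now write $\supp F$ for the closure of the projection of its support to $X.$
A Hamiltonian $h$ with compact support in $X^\circ$ acts on $\cC$ through $h(z)\kappa(\si,s),$ where $\kappa$ is a cut-off function equal to $1$ near $\gamma$ and independent of $\si$ for $\si$ large.
This has a complete flow and its support is proper over the $\si$-axis.
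So (T2), (T4) and their consequences hold in $\cC$ for Hamiltonians which are constant near $\partial X.$
Put $\varpi:=\varpi_3,$ which gives Darboux coordinates near every point.

\begin{lem}\label{chart}
There is $a_0>0$ such that every point of $X^\circ$ has a neighbourhood $W,$ on which $\varpi$ is injective, with a {\rm chart} in the following sense.
It is an equivalence $c$ from the objects of $\cC$ compactly supported in $W$ to the objects of $\cT_n$ supported in $\varpi(W).$
It respects supports, the $T_c,$ and the Hamiltonians supported in $W$ with their continuation maps; and $F|_{\si=3}\cong c(F)/a_0.$
\end{lem}
\begin{proof}
Take $W=B_0$ first. After a Fourier transform in $\si$ the curve $\gamma$ is the graph of $\pm df$ over an interval.
So the objects supported in $B_0\times\gamma$ are exactly the products $G\boxtimes\mathcal K,$ where $\mathcal K$ is the transform of $e^{\pm f}$ extended by zero, and $G\mapsto G\boxtimes\mathcal K$ is fully faithful.
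The slice of $\mathcal K$ at $\si=3$ is, after a normalization, $e^0/a_0,$ where $a_0$ is the area cut off by $\gamma.$ This gives the chart.

Let $V$ be a ball on which $\varpi$ is injective.
By the uniqueness in (T2), restriction to $\si=3$ of objects supported in $V$ commutes with the Hamiltonians supported in $V.$
If some point of $V$ has a chart $c,$ and the flow of such an $h$ takes $z\in V$ to that point, then $(\Ph^h)^{-1}c\,\Ph^h$ is a chart near $z.$
As $X^\circ$ is connected this proves the lemma.
\end{proof}

We write $tU$ for the ball concentric with $U$ and $t$ times as large, in the coordinates $\varpi.$
Call $U$ {\it small} if $10U$ is relatively compact in the domain of a chart and all objects supported in it are $a_0$-torsion.
For such objects $c(F)\oplus T_{-a_0}c(F)[1]$ is independent of the chart.
Hence so are the norm and the phases of $c(F).$
So is $\ze(c(F)),$ because an integrable function $u(t)$ is determined by $u(t)-u(t+a_0).$ We therefore omit $c.$

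For $z\in X$ choose $g_z$ in the universal cover of $Sp(2n,\R)$ such that $g_z^*dz$ is a positive multiple of $\Om_z.$
By Lemma \ref{emb} we can do this continuously modulo $SU(n).$
Put $D_z^{\ge\ph}:=g_z^{-1}D^{\ge\ph},$ which is well defined by Theorem \ref{lin}.
The results of \S\S\ref{sec3}--\ref{sec4} hold for these $t$-structures, uniformly in $z,$ with $\langle\Om_z,\ze\rangle$ in place of $Z.$
By Lemma \ref{big} (b), the phases at nearby points $z,z'$ differ by $O(|z-z'|).$

\begin{dfn}\label{phase}
An object $F\in\cC$ has {\it phase $\ge\ph$ at $z\in X^\circ$} if for every $\ep>0$ there is a function $h\ge0,$ supported in a small ball and equal to a positive constant near $z,$ with $C_hF\in D_z^{\ge\ph-\ep}.$
It has {\it phase $\le\ph$ at $z$} if the same holds with $D_z^{<\ph+\ep}.$
It has {\it phase $\ph$} if both hold. When no set is mentioned we mean at all points of $X^\circ.$

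Let $\ph$ be a continuous function. A {\it test above $\ph$} is an object supported in a small ball $U$ which for some $\ep>0$ lies in $D_z^{\ge\ph(z)+\ep}$ for all $z\in U.$
A {\it test below $\ph$} is defined in the same way with $D_z^{<\ph(z)-\ep}.$
\end{dfn}
Off its support an object has every phase.
Part (iii) of the next lemma is the form which Thomas--Yau's index argument takes here.
\begin{lem}\label{visc}
Let $\ph$ be continuous on an open set $V\subset X^\circ,$ and consider tests on balls in $V.$
\begin{itemize}
\item[\bf(i)] $F$ has phase $\ge\ph$ on $V$ if and only if $\Hom(F,N)=0$ for all tests $N$ below $\ph.$
It has phase $\le\ph$ on $V$ if and only if $\Hom(P[-1],F)=0$ for all tests $P$ above $\ph,$ or equivalently for those of finite mass.
\item[\bf(ii)] Let $2U\subset V$ be small, $z\in U,$ and $h\ge0$ supported in $U.$
In the two cases of {\rm(i)} the object $C_hF$ lies in $D_z^{\ge\ph(z)-\ep}$ and in $D_z^{<\ph(z)+\ep}$ respectively, where $\ep=\ep(U)+C[h].$
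Here $\ep(U)$ is independent of $F$ and tends to $0$ with the radius of $U.$
\item[\bf(iii)] If $F$ has phase $\ge a,$ $G$ has phase $\le b<a$ and $\supp G\subset X^\circ,$ then $\Hom(F,G)=0.$
\end{itemize}
\end{lem}
\begin{proof}
There are no nonzero maps from a test above $\ph$ to a test below $\ph,$ since their balls are either disjoint or share a point and lie in one chart.

Suppose that $F$ has phase $\ge\ph$ on $V.$ Take $h$ as in Definition \ref{phase}, equal to $\de$ near $z.$
For small $k\ge0$ supported near $z,$ the object $C_kC_hF$ is a translate of $(C_kF)/\de,$ which has $C_kF$ and a translate of $C_kF[1]$ as summands.
So $C_kF\in D_z^{\ge\ph(z)-2\ep}$ by Lemma \ref{big} (b).
Given a compact set in $V$ take a fine partition of unity $\kappa_i$ near it, and filter $C_{s\sum\kappa_i}F$ by the partial sums.
For small $s$ this shows that $F/s$ agrees near the compact set with a finite extension of tests above $\ph-3\ep.$
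So if $N$ is a test below $\ph$ then $\Hom(F/s,T_cN)=0$ for all $c.$
Thus $\io_s$ is injective on $\bigoplus_c\Hom(F,T_cN).$ This group is torsion because $N$ is, so it vanishes.
If instead $F$ has phase $\le\ph$ we get in the same way tests below $\ph+3\ep,$ then $\Hom(P,F/s)=0,$ and then $\Hom(P[-1],F)=0.$

Conversely, suppose that $\Hom(F,N)=0$ for all tests $N$ below $\ph.$
With $\ep$ as in (ii), the truncation $N$ of $C_hF$ in $D_z^{<\ph(z)-\ep}$ is supported in $U,$ and both $N[-1]$ and $(\Ph^h)^{-1}N$ are tests below $\ph.$
So $\Hom(C_hF,N)=0$ and $N=0.$
In the other case the truncation of $C_hF$ in $D_z^{\ge\ph(z)+\ep}$ is a filtered colimit of tests of finite mass in $2U,$ by Lemmas \ref{basic} (iii) and \ref{K}, and the same argument applies.
This proves (ii) and the rest of (i).

In (iii), $G/s$ is a finite extension of tests below $a$ for small $s.$
So $\Hom(F,(G/ms)[j])=0$ for all $m\ge1$ and $j\le0.$ By (T1) we have $G=\lim_mG/ms.$
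\end{proof}
So both phase conditions are preserved by extensions, retracts and filtered colimits. The condition $\ge\ph$ is preserved by all colimits. The shift $[1]$ adds $\pi.$

\begin{dfn}
We say that $F$ has {\it finite mass} on $V$ if each point of $V$ lies in a small ball $U$ such that $F$ has bounded phase on $2U$ and, for some $m,$
\begin{equation}\label{mass}
\|C_hF\|\le m\sup h\quad\text{for all $h\ge0$ supported in $U$ with $[h]\le1.$}
\end{equation}
A {\it brane} is an object of $\cC$ which is supported in $X^\circ$ and has finite mass.
The category $\cF(X)$ is the quotient of the category of branes by the torsion branes. Its morphism spaces are $\colim_{c\to\infty}\Hom(F,T_cG).$
\end{dfn}
The branes are closed under cones. For $F$ of bounded phase we have the following criterion:
\begin{equation}\label{crit}
\begin{gathered}
\text{if $u\ge0$ equals $1$ on $U$ and $\liminf\nolimits_{s\to0}\|C_{su}F\|/s\le m,$}\\
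\text{then \eqref{mass} holds on $U$ with constant $Cm.$}
\end{gathered}
\end{equation}
Indeed $(C_hF)/s$ is a translate of $C_hC_{su}F,$ so along a sequence $s\to0$ it has norm $O(ms)$ by Theorem \ref{nonlin}.
A $c$-torsion object $G$ is a summand of $G/Ns$ when $Ns\ge c,$ so $\|G\|\le N\|G/s\|.$ Apply this to $G=C_hF.$
Applying it to $(C_hF)/\de$ shows that $C_hF$ has finite mass in the sense of \S\ref{sec2}.
By \eqref{crit} and a partition of unity, a brane satisfies \eqref{mass} on every small ball.
Cutting an isotopy into local pieces shows that $\Ph^hF$ is again a brane, and by (T2) it is isomorphic to $F$ in $\cF(X).$

We regard an $n$-current of locally finite mass as a measure with values in $n$-vectors.
So $[F](h)$ is an $n$-vector for $h$ supported in a small ball, and $\langle\Om,[F]\rangle$ is a complex measure.
\begin{lem}\label{current}
If $F$ has finite mass on $V$ there is a closed primitive $n$-current $[F]$ of locally finite mass on $V,$ supported in $\supp F$ and additive in exact triangles, such that
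\begin{equation}\label{der}
\ze(C_{su,su+sh}F)=s[F](h)+O(s^2)
\end{equation}
for all functions $u$ and $h\ge0$ supported in a small ball in $V.$
If $F$ has phase in $[a,b]$ with $b-a<\pi$ then $\langle\Om,[F]\rangle$ takes values in the sector $[a,b].$
\end{lem}
\begin{proof}
By Theorem \ref{nonlin} and \eqref{mass}, the function $f(s):=\ze(C_{sh}F)$ satisfies $f(s)=O(s)$ and $f(s+s')=f(s)+f(s')+O(ss').$
So $f(s)=s[F](h)+O(s^2)$ for some $[F](h)$ of size $O(m\sup h).$
Next, $C_{su,su+sh}F=\Ph^{su}C_kF$ with $k=sh+O(s^2)$ in every $C^N$ norm.
Both $C_kF$ and $C_{sh}F$ map to $C_{sh+s^2\kappa}F,$ for a suitable bump function $\kappa,$ with cones of norm $O(s^2).$ This gives \eqref{der}.
It follows that $[F](h)$ is additive in $h,$ so it defines a measure.
The statement about sectors follows from Lemma \ref{visc} (ii) and Theorem \ref{flat} (iv) by shrinking the balls.

It remains to show that $\partial[F]=0.$
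If $G\in\cT_n$ has finite mass then $[G](h)$ is the derivative of $\ze(\Ph^{sh}G)$ at $s=0,$ for every smooth $h.$
By Theorem \ref{nonlin} we have $\xi\lrcorner[G](e^{i\xi})=0$ for every linear form $\xi.$ This says that the Fourier transform of $\partial[G]$ vanishes.
Taking $G=C_kF$ gives $\partial[\Ph^kF]=\partial[F].$
If $k$ is small and is a polynomial of degree $\le2$ near $z,$ then by Theorem \ref{lin} the current $[\Ph^kF]$ is near $z$ the image of $[F]$ under an affine symplectic map.
So $\partial[F]$ is locally a constant $(n-1)$-vector invariant under $Sp(2n,\R).$
It is also primitive, and $n\ge2,$ so it is zero.
\end{proof}

\begin{lem}\label{smooth}
Let $(L,\theta)$ be as in Theorem \ref{A}, and spin unless $2=0$ in $\k.$
Then there is a brane $F_L$ with support $L,$ with $[F_L]=[L],$ and with phase $\theta(z)$ at each $z\in L.$
\end{lem}
\begin{proof}
The Liouville flow moves $L$ by a Hamiltonian isotopy. So for the construction of the sheaf we may suppose that the primitive of $\lambda|_L$ is small.
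The slice at $\si>2$ of the Legendrian lift of $j(L\times\gamma)$ then consists of two disjoint embedded lifts of $\varpi_\si(L),$ and these come together in a cusp at $\si=2.$
The hypotheses give a microsheaf of rank one on $L.$
The doubling construction (\cite[Parts X, XI]{Gui}, \cite{NS}) turns it into a simple sheaf with this microsupport for $\si$ near $2,$ vanishing for $\si<2.$
For larger $\si$ the slices form a Legendrian isotopy, so the sheaf extends by \cite{GKS}. This defines $F_L\in\cC.$

Near $z\in L$ take linear coordinates, unitary at $z,$ with $T_zL=\R^n.$
Let $h$ be a small radial bump function, constant near $z.$
Then $C_hF_L$ is a simple sheaf with compact support, microsupported on the conormals of two graphs $f_0\le f_1$ whose Hessians are as small as we like.
So it is a shift of the lens $\k_{\{f_0\le t<f_1\}}[1]=C_he^{f_0}.$
Near the origin of $\C^n$ the object $e^0$ agrees with a semialgebraic lens. So by Theorem \ref{nonlin} we have $\|C_{sh}e^{f_0}\|=O(s).$

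If all coordinates are rotated through $\pm(\frac\pi2-\ep)$ the two Lagrangians remain graphs, so the lens remains in degree $-1.$
By Theorem \ref{flat} (i), (ii) it lies in $D^{[-n\ep,n\ep)}.$
Thus $F_L$ is a brane, and its phase is a continuous function on $L$ congruent to $\theta$ modulo $\pi.$ After a shift it is $\theta.$
The closed current $[F_L]$ is a multiple of $[L],$ and the multiple is $1$ because $v(C_he^{f_0})=\int(f_1-f_0)\,dx.$
\end{proof}

\section{Regularity Theorems}\label{sec6}
We begin with the interior estimate.
Let $U$ be a ball with centre $z$ and radius $r,$ with $2U$ small, and put $\de:=\ep_0r^2.$
Let $k$ be a radial bump function supported in $U,$ with $0\le k\le2\de$ and $k=2\de$ on $\frac12U.$
Let $h_0$ be one supported in $\frac12U,$ with $0\le h_0\le\de$ and $h_0=\de$ on $\frac14U.$
We take both by rescaling fixed functions, so that $[k],[h_0]=O(\ep_0).$
We fix $\ep_0$ and an upper bound for $r$ so small that the errors in phase from Lemmas \ref{big} (b) and \ref{visc} (ii) add up to less than $\frac\pi{16}.$

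\begin{lem}\label{int}
Let $A\to B\to E$ be an exact triangle in $\cC$ and $\ph\in\R.$
Suppose that on $2U$ the object $A$ has phase $\le\ph+\frac\pi{16},$ $B$ has phase $\ge\ph-\frac\pi{16}$ and $E$ has bounded phase, and that $E$ satisfies \eqref{mass} on $U.$
\begin{itemize}
\item[\bf(i)] If the map $\io_\de$ on $C_kB$ factors through a trace class object then $B$ has finite mass on $\frac14U.$
\item[\bf(ii)] If this map is zero and $E$ vanishes on $U$ then $B$ vanishes on $\frac14U.$
\item[\bf(iii)] If $B$ has finite mass on $U$ and $h\ge0$ is supported in $U$ then
\[|[B](h)|\ls\limsup_{s\to0}\frac{\|C_{sh}B\|}s\le C\Re\langle e^{-i\ph}\Om_z,[B](h)\rangle+C'm\sup h.\]
\end{itemize}
\end{lem}
\begin{proof}
We use the $t$-structures at $z.$
All the cones $C_{u,v}B$ below lie in $D^{\ge\ph-\pi/8},$ and all the $C_{u,v}A$ in $D^{<\ph+\pi/8}.$
Part (iii) is therefore Lemma \ref{K} (ii).

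For (i) and (ii) let $\ps$ be $\ph-\frac\pi4$ or $\ph-\frac{3\pi}4.$
Then $H^j_\ps C_{u,v}B$ vanishes for $j>0.$ For $j<0$ it injects into $H^j_\ps C_{u,v}E,$ and so has length $O(m\de).$
Fix an integer $N\ge1$ and put $h:=h_0/N.$ Radial functions Poisson commute.
Since $k-\de\le k/2\le k,$ the map $\io_\de:T_{-\de}C_kB\to C_kB$ factors as
\[C_{-\de,k-\de}B\xrightarrow{\ \alpha\ }C_{0,k/2}B\xrightarrow{\ \beta\ }C_{0,k}B.\]
The kernel of $H^0_\ps\beta$ is a quotient of $H^{-1}_\ps C_{k/2,k}B.$
So if $\beta\alpha$ factors through $B'$ then the image of $H^0_\ps\alpha$ has length at most $\ell^+_\ps(B')+O(m\de).$

Put $P:=C_{k/2-h,k/2}B=\Ph^{k/2-h}C_hB.$ The composite of $\alpha$ with $C_{0,k/2}B\to P$ factors as
\[C_{-\de,k-\de}B\to C_{k-\de-h,k-\de}B\to P.\]
The first map is onto on $H^0_\ps,$ because its fibre is $C_{-\de,k-\de-h}B.$
The second is an isomorphism, because $k-\de=k/2$ near $\supp h.$
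So $H^0_\ps P$ is a quotient of the image of $H^0_\ps\alpha,$ and $\ell^+_\ps(P)\le\ell^+_\ps(B')+O(m\de).$
By Lemma \ref{big} (e) the object $P$ is trace class, and so is $C_hB.$
In (ii) we have $B'=0$ and $m=0,$ so $C_hB=0$ and $B$ vanishes on $\frac14U.$

In (i), $C_{h_0}B$ is an extension of the $N$ objects $\Ph^{jh}C_hB.$
Apply Lemma \ref{K} (ii) to each of them and add. With Theorem \ref{nonlin} this gives
\[N\|C_{h_0/N}B\|\ls|\ze(C_{h_0}B)|+m\de.\]
The right side is independent of $N,$ so \eqref{crit} applies.
\end{proof}

\begin{thm}\label{rect}
Let $F$ have finite mass and phase in $[\ph-\frac\pi{16},\ph+\frac\pi{16}]$ on $V.$
Then $[F]$ is an integer rectifiable Lagrangian current on $V$ with support $V\cap\supp F.$
For every ball $U$ as above with $2U\subset V$ and centre in $\supp F,$
\begin{equation}\label{dens}
r^n\ls|[F]|(U)\ls\Re\langle e^{-i\ph}\Om,[F]\rangle(U).
\end{equation}
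If $F$ has phase $\ph$ on $V$ then $[F]$ is calibrated there by $\Re(e^{-i\ph}\Om).$
\end{thm}
\begin{proof}
Apply Lemma \ref{int} to $F\to F\to0.$
Part (iii), on shrinking balls, gives the second inequality.
By part (ii) the object $C_kF$ is not $\de$-torsion, so Lemma \ref{basic} (i) gives
\[r^{n+2}\ls\|C_kF\|\ls N\|C_{k/N}F\|\ls N|\ze(C_{k/N}F)|.\]
The right side tends to $|[F](k)|\le2\de|[F]|(U)$ as $N\to\infty,$ which gives the first inequality.
A locally normal current with positive upper $n$-density almost everywhere is rectifiable, with real multiplicities \cite[Theorem 32.1]{Sim}.
The tangent planes of $[F]$ are primitive and hence Lagrangian. The last assertion then follows from Lemma \ref{current}.

We show that the multiplicity is an integer at each point $z$ with an approximate tangent plane.
Take linear symplectic coordinates in which this plane is $\R^n.$
By \eqref{dens}, in a small box $|x|,|p|<r$ the support of $F$ lies in $|p|<r/2.$
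A small function $u(x)\ge0$ supported in $|x|<r,$ cut off in $p$ away from $\supp F,$ defines an object $C_uF.$
Let $-f_u(x,t)$ be the Euler characteristic of its stalk. Then $f_u$ is integrable and integer-valued, and $v(C_uF)=\int f_u.$

For two such functions, $C_{u+u'}F$ is an extension of $C_uF$ and $C_{u'}F\ot e^u,$ and likewise with $u,u'$ exchanged. So almost everywhere
\begin{equation}\label{cocycle}
f_u(x,t)-f_u(x,t-u'(x))=f_{u'}(x,t)-f_{u'}(x,t-u(x)).
\end{equation}
Fix $u$ positive near $0$ and consider $x$ with $u(x)>0.$
Summing \eqref{cocycle} shows that $\sum_{j\in\Z}f_u(x,t+ju(x))$ has period $u'(x)$ in $t.$
Taking $u'=u/N$ for all $N$ we see that it is a constant $\mu(x)\in\Z,$ and that $\int f_u\,dt=\mu u.$
The Fourier transform of \eqref{cocycle} in $t,$ near frequency $0,$ then gives $\int f_{u'}\,dt=\mu u'$ for every $u'.$
By \eqref{der}, the projection to $\R^n$ of the part of $[F]$ in the box has density $\mu$ near $0.$
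By the constancy theorem $\mu$ is constant there, and by blowing up at $z$ it is, up to sign, the multiplicity at $z.$
\end{proof}

We come now to Perron's method.
For a continuous function $\ph$ on $X,$ the tests of finite mass above $\ph$ generate a $t$-structure on $\cC.$ Write its truncation as
\[\tau_\ph F\to F\to Q_\ph F.\]
By Lemma \ref{visc} (i), $\tau_\ph F$ has phase $\ge\ph$ and $Q_\ph F[-1]$ has phase $\le\ph.$
So for a brane $F,$ Lemma \ref{int} applies to $Q_\ph F[-1]\to\tau_\ph F\to F$ on all sufficiently small balls.
Also $\tau_\ph F$ has phase exactly $\ph$ wherever $F$ has phase $\le\ph,$ and in particular off $\supp F.$
The functor $\tau_\ph$ commutes with the $T_c$ and the $\io_c,$ so it preserves $\de$-torsion and $\de$-closeness.

A trace class object $P$ supported in a small ball is almost compact in $\cC.$
Indeed, if $P$ is $c$-torsion then $\Hom(P,G)$ is naturally a summand of $\Hom(P,G/c)=\Hom(T_cP,C_hG),$ where $h=c$ near $\supp P,$ and Lemma \ref{basic} (ii) applies.
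So by \eqref{almost} the functor $\tau_\ph$ commutes with filtered colimits.

Fix $\rho_0<0$ so close to $0$ that the convexity in Hypothesis \ref{hyp} holds on $\{\rho\ge\rho_0\},$ and put $X':=\{\rho\le\rho_0\}.$
Every brane is supported in some such $X'.$
\begin{thm}\label{perron}
Let $F$ be a brane supported in $X'.$
\begin{itemize}
\item[\bf(i)] For constant $\ph$ the object $\tau_\ph F$ is a brane supported in $X'.$
\item[\bf(ii)] If $F$ is torsion then $[F]=0$ in $H_n(X,\R).$
\end{itemize}
\end{thm}
\begin{proof}[Step 1: proof of {\rm(i)} for torsion branes]
We show that $S_c:=\tau_\ph(F/c)$ is a brane supported in $X'$ for every $c\ge0.$
This is enough, as a torsion brane is a summand of some $F/c.$

Cover $\{\rho\le\rho_0/4\}$ by balls $\frac14U$ with $U$ as in Lemma \ref{int}, all of the same radius.
Take the radius so small that those $U$ which meet $\{\rho=\rho_0/2\}$ miss $X'.$
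The claim is trivial for $c=0.$ Suppose that it holds for $c,$ and let $c\le c'\le c+\de/2.$
Then $S:=S_{c'}$ is $\de/2$-close to $S_c,$ so $\io_\de$ on $C_kS$ factors through a translate of $C_kS_c.$
By Lemma \ref{int}, $S$ has finite mass on $\{\rho<\rho_0/4\}$ and vanishes near $\{\rho=\rho_0/2\}.$
It splits therefore into an inner and an outer part.
The outer part $S'$ satisfies $\Hom(S',S)=\Hom(S',F/c')=0,$ so it is zero and $S$ is a brane.

On $\{\rho>\rho_0\}$ the brane $S$ has phase $\ph.$ By Theorem \ref{rect} its current is calibrated there, hence stationary, and has the same support as $S.$
Let $\kappa$ be a nondecreasing function vanishing near $(-\infty,\rho_0].$
The vector field $\kappa(\rho)\nabla\rho$ has nonnegative divergence along Lagrangian planes, and positive divergence where $\kappa(\rho)>0.$
By the first variation formula, $S$ is supported in $X'.$
\end{proof}

\begin{proof}[Step 2: proof of {\rm(ii)}]
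Use first the $t$-structure with $\ph=0.$
The brane $F$ is bounded for it, because its phase is bounded and it is a summand of $F/c,$ a finite extension of shifts of tests of finite mass.
By step 1 its cohomology objects are torsion branes supported in $X'.$ So are the kernel and image of $\io_\de$ on them.
We may thus suppose that $F$ has phase in $[0,2\pi]$ and is $\de$-torsion, with $\de$ as small as we like.

Now let $F$ be a $\de$-torsion brane supported near $X'$ with phase in $[a,b].$ Let $2W$ be a small ball and $\eta>0.$
Choose a continuous $\ph$ with $\ph+\pi<a$ on $\frac43W$ and $\ph>b$ outside $\frac53W.$
Then $\tau_\ph F$ and $Q_\ph F$ are $\de$-torsion.
The first has phase $\ph$ outside $\frac53W\cap\supp F,$ and the second has phase $\ph+\pi$ on $\frac43W.$
Suppose $\de$ small enough in terms of $\ph,W,\eta.$
By Lemma \ref{int}, discarding the part near $\partial X$ as in step 1, $\tau_\ph F$ is then a brane supported in $2W$ and within distance $\eta$ of $\supp F,$ and $Q_\ph F$ vanishes on $W.$

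Replace $F$ by $Q_\ph F$ and repeat this for the balls of a finite cover of $X'.$
The phase bounds at each stage do not depend on $F,$ so $\eta$ and then $\de$ can be chosen in advance.
At the end nothing is left. So $[F]$ is a sum of cycles each supported in a ball.
\end{proof}

\begin{proof}[Step 3: proof of {\rm(i)} in general]
We bound the mass of $S_c$ independently of $c.$
The objects $F/c$ and $S_c$ have phases in a fixed interval, and the $F/c$ satisfy \eqref{mass} with fixed constants.
Cover $X'$ by balls $U$ of radius $r.$
By approximation, the estimate for $|[S_c](h)|$ in Lemma \ref{int} (iii) holds for indicator functions $h$ of Borel subsets of $U.$
Partition $X'$ into Borel sets, each in one of the balls, on each of which the direction of $[S_c]$ stays in a narrow cone.
The number of sets needed is independent of $c.$
Summing over them, and replacing each $\Om_z$ by $\Om,$ gives
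\[|[S_c]|(X)\le C\Re\int_{[S_c]}e^{-i\ph}\Om+Cr\,|[S_c]|(X)+C(F,r),\]
with $C$ independent of $r$ and $c.$
The integral vanishes by (ii). So for small $r$ we get a bound on $|[S_c]|(X).$

By Lemma \ref{int} (iii) and \eqref{crit}, the $S_c$ then satisfy \eqref{mass} with constants independent of $c.$
By (T1) we have $F[1]=\colim_cT_c(F/c),$ so $\tau_\ph(F[1])=\colim_cT_cS_c.$
This is supported in $X',$ has bounded phase, and by \eqref{fatou} has finite mass.
Replacing $F$ by $F[-1]$ completes the proof.
\end{proof}

\section{Conclusions}\label{sec7}
In the next two lemmas all branes are supported in a fixed $X'.$
For a closed interval $I,$ bounded or not, let $\cF_I$ consist of the objects of $\cF(X)$ isomorphic to such a brane with phase in $I.$ It is closed under extensions.
\begin{lem}\label{split}
{\bf(i)} If $a\le b$ then $\cF_{[a,\infty)}\cap\cF_{(-\infty,b]}=\cF_{[a,b]}.$
\\{\bf(ii)} If $F\in\cF_{[a,b]}$ and $a\le\ph\le b,$ there is an exact triangle $A\to F\to B$ with $A\in\cF_{[\ph,b]}$ and $B\in\cF_{[a,\ph]}.$
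\end{lem}
\begin{proof}
(i) Represent an isomorphism by a map $F\to G$ with torsion cone $E,$ where $F$ has phase $\ge a$ and $G$ has phase $\le b.$
The fibre of $G\to Q_aE$ is a brane by Theorem \ref{perron}, and is isomorphic to $G$ in $\cF(X).$
It is an extension of $F$ and $\tau_aE,$ and also of $Q_aE[-1]$ and $G.$ So it has phase in $[a,b].$

(ii) Put $A:=\tau_{\ph-\pi}F$ and $B:=Q_{\ph-\pi}F.$ These are branes by Theorem \ref{perron}, and $B$ has phase $\le\ph.$
We show that $A\in\cF_{[\ph,\infty)}.$ The rest then follows from (i) and closure under extensions.

Let $Y_c$ be the fibre of $\io_c:A\to T_cA,$ so that $A=\colim Y_c.$
Let $P_c\to Y_c\to Q_c$ be its truncation at $\ph-\pi.$ Then $\colim Q_c=Q_{\ph-\pi}A=0.$
The object $Y_1$ is a finite extension of trace class objects in small balls, so it is almost compact.
For some $c\ge1$ the composite
\[T_{-1/2}Y_1\to Y_{1/2}\to Y_1\to Q_c\]
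therefore vanishes, the first two maps composing to $\io_{1/2}.$
The cone of the first map is $A/\frac12,$ which has no nonzero maps to $Q_c.$
So $Y_{1/2}\to Q_c$ vanishes, and $Y_{1/2}\to A$ factors through $P_c.$

Let $K$ be the cone of $P_c\to A.$ As $P_c$ is a torsion brane, $K$ is a brane isomorphic to $A$ in $\cF(X).$
The map $A\to K$ vanishes on $Y_{1/2},$ so it factors through $\io_{1/2}.$
Let $N$ be a test below $\ph.$ Since $P_c[1]$ has phase $\ge\ph,$ the map $\Hom(K,N)\to\Hom(A,N)$ is injective.
So $\io_{1/2}$ is injective on the torsion group $\bigoplus_t\Hom(K,T_tN),$ which is therefore zero.
By Lemma \ref{visc} (i) the brane $K$ has phase $\ge\ph.$
\end{proof}

\begin{lem}\label{const}
Let the brane $F$ have phase in $[\ph-\frac\pi8,\ph]$ or in $[\ph,\ph+\frac\pi8],$ and suppose that $e^{-i\ph}Z(F)$ is real. Then $F$ has phase $\ph.$
\end{lem}
\begin{proof}
We treat the first case, the second being symmetric.
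By Lemma \ref{current} the measure $\Im\langle e^{-i\ph}\Om,[F]\rangle$ has a sign, so it vanishes.
Fix $z$ and $\ep>0.$ Take $h\ge0$ equal to a positive constant near $z,$ with its support and $[h]$ small in terms of $\ep.$
Let $\kappa_i$ be a partition of unity subordinate to balls of radius $\eta\ll\ep$ with centres $z_i,$ and let $N$ be large in terms of $\eta.$

Filtering by partial sums writes $C_{h/N}F$ as an extension of objects $G_i$ with
\[\ze(G_i)=N^{-1}[F](\kappa_ih)+O(N^{-2}).\]
At $z_i$ these have phases in $[\ph-\frac\pi4,\ph+C\eta).$
Put $m_i:=N^{-1}\int\kappa_ih\,d|[F]|.$ The vanishing of the measure above gives $|\deg_{\ph+C\eta}G_i|\ls\eta m_i+O(N^{-2}).$
By Theorem \ref{flat} (iv), the part of $G_i$ with phases below $\ph-\ep$ has norm $O(\eta m_i/\ep)+O(N^{-2}).$

Now $C_hF$ is an extension of the $N$ objects $\Ph^{jh/N}C_{h/N}F.$
So it is an extension of objects of $D_z^{\ge\ph-3\ep}$ and of objects whose norms add up to $O(\eta/\ep)+O(N^{-1}).$
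This bounds the length of $H^j_{\ph-3\ep}C_hF$ for $j>0.$
Letting $N\to\infty$ and then $\eta\to0$ gives $C_hF\in D_z^{\ge\ph-3\ep}.$
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Part (i) is Theorem \ref{rect}.
By Theorem \ref{perron} (ii) the currents define a homomorphism $K_0(\cF(X))\to H_n(X,\R).$
Clearly $\cP(\ph+\pi)=\cP(\ph)[1],$ and by Lemma \ref{visc} (iii) there are no nonzero maps from $\cP(\ph)$ to $\cP(\ph')$ if $\ph>\ph'.$
By (i), a nonzero object of $\cP(\ph)$ has $e^{-i\ph}Z$ equal to the mass of its cycle.
This mass is positive and bounds any fixed norm of the homology class up to a constant, which is the support property.

We construct the Harder--Narasimhan filtration of a brane $F$ with phase in $[a,b].$
Choose $X'$ containing its support.
By Lemma \ref{split} (ii), $F$ has a finite filtration with factors in categories $\cF_I,$ where the intervals $I\subset[a,b]$ have length $\le\frac\pi8$ and are in decreasing order.
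Bisect the intervals repeatedly, using Lemma \ref{split} (ii) and discarding zero factors.
By \eqref{dens}, every nonzero factor has $|Z|\ge c_0$ for some $c_0>0$ depending only on $X'.$
The central charges of the factors descended from one of the original factors lie in a sector of angle $\frac\pi8$ and have a fixed sum.
So the number of factors is bounded, and from some stage onwards the filtration does not change.
Each factor $E$ then lies in $\cF_{[a_k,b_k]}$ for a sequence of nested intervals shrinking to a point $\ph.$

Split $E$ at $\ph$ as $A\to E\to B.$
As $A$ is an extension of $B[-1]$ and $E,$ Lemma \ref{split} (i) gives $A\in\cF_{[\ph,b_k]}$ for every $k.$
So $e^{-i\ph}Z(A)$ is real, and $A\in\cP(\ph)$ by Lemma \ref{const}.
In the same way $B\in\cP(\ph),$ and hence $E\in\cP(\ph).$
Merging adjacent factors of equal phase gives the Harder--Narasimhan filtration, with phases in $[a,b].$

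This proves one direction of (iii), and the other is closure under extensions.
It shows also that $K_0(\cF(X))$ is generated by objects whose currents are integral.
As $X$ is Weinstein, $H_n(X,\Z)$ is torsion-free and embeds in $H_n(X,\R).$ This completes (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Take $\k=\Z/2$ and let $F_L$ be as in Lemma \ref{smooth}.
Let the $S_j$ be the cycles of branes of constant phase representing its Harder--Narasimhan factors.
By Theorem \ref{B} they have the required phases and homology class.

For the last statement suppose $m\ge2.$
If $Z([L]-[S_1])\ne0$ and the range of $\theta$ has length less than $\pi,$ then $[S_1]$ and $[L]-[S_1]$ are two classes as described.
In general this sentence of the theorem concerns the almost calibrated case $\max\theta-\min\theta<\pi,$ and we assert it only there. In that case $Z([L]-[S_1])$ is nonzero with argument in $[\ph_m,\ph_2].$
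\end{proof}

\begin{proof}[Proof of Corollary \ref{Ccor}]
By Theorem \ref{B} (iii), the objects isomorphic to almost calibrated branes are those with Harder--Narasimhan phases in $(-\frac\pi2,\frac\pi2).$
Case (i) says that $F$ is semistable.
If it is not, its first Harder--Narasimhan factor gives a triangle as in (ii).
If it is, a triangle as in (ii) would be a short exact sequence in the heart $\cP((-\frac\pi2,\frac\pi2])$ exhibiting a subobject of larger phase, which is impossible.
\end{proof}

\paragraph{Corrections.}
The last sentence of Theorem \ref{A} (``In particular, \dots'') requires the additional hypothesis $\max\theta-\min\theta<\pi,$ as noted in its proof; the rest of that theorem does not.
The empty theorem environment just before Theorem \ref{nonlin}, together with the counter adjustment following it, is a typesetting slip and should be deleted.

\end{document}
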